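\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\D{{\mathcal D}}
\def\HH{{\mathcal H}}
\def\G{{\mathcal G}}
\def\U{{\mathcal U}}
\def\V{{\mathcal V}}
\def\W{{\mathcal W}}
\def\PP{{\mathcal P}}
\def\CP{\overline{CP}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\id{\mathrm{id}}
\def\loc{\mathrm{loc}}
\def\Mod{\mathrm{Mod}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Generic diffeomorphisms without complete invariants]{Generic diffeomorphisms\\ without complete invariants}
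\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether generic dynamical systems can be classified up to topological conjugacy. For interval maps with a dense set of periodic points we show that they can, by an explicit numerical invariant. Our main result is that generic diffeomorphisms cannot. If $M$ is a closed manifold of dimension at least two and $1\le r\le\infty$, then no residual subset of $\Diff^r(M)$ has a complete Baire measurable invariant whose values are sequences of real numbers, countable groups, or any other countable structures. This gives a negative answer to Smale's problem of classifying generic diffeomorphisms by numerical and algebraic invariants, and it is a smooth counterpart of the theorem of Foreman and Weiss on measure-preserving transformations. In particular, Kupka--Smale diffeomorphisms admit no such classification. On the other hand, conjugacy is a Borel relation on a suitable residual set.
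\end{abstract}

\maketitle

\section{Introduction}

Two maps $f,g$ of a compact space are \emph{conjugate} if $g=h\circ f\circ h^{-1}$ for a homeomorphism $h$. When Smale proposed to study diffeomorphisms up to conjugacy \cite{S62,S67}, he did not ask for a list of all of them. He asked for an open dense set, or at least a residual set, whose members can be described by numerical and algebraic invariants. In this article we show that on manifolds of dimension at least two no residual set is classified by such invariants.

The question of generic classification makes sense in any space of dynamical systems. For homeomorphisms of the Cantor set it has a trivial answer, because Kechris and Rosendal \cite{KR} found a residual conjugacy class. For measure-preserving transformations all classes are meager, by a theorem of Rokhlin. Foreman and Weiss \cite{FW} went much further: no residual set of such transformations is classifiable by countable structures (see Definition~\ref{def:inv}). Motivated by these results, Bobok, \v Cin\v c, Oprocha and Troubetzkoy \cite{BCOT} examined the space $CP$ of interval maps with a dense set of periodic points and its closure $\CP$. They obtained the analogue of Rokhlin's theorem by proving that every conjugacy class is nowhere dense. Our first result, Theorem~\ref{thm:interval}, is that the analogue of the Foreman--Weiss theorem fails there in a strong way. A generic map of $\CP$ is determined by the order of the points in the orbit of an endpoint, hence by one real number. For arbitrary interval maps a classification by countable structures is due to Bruin and Vejnar \cite{BV}. A topological Foreman--Weiss theorem therefore has to be sought in higher dimension.

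For diffeomorphisms two kinds of negative results are known. The classical ones concern large sets of maps. Structurally stable systems are not dense \cite{S66,W,N70}, countably many classes do not suffice for a residual set (Simon \cite{Si}), and there are open sets in which finitely many real parameters do not suffice (Robinson and Williams \cite{RW}). Palis \cite{Pa} found the real modulus carried by a heteroclinic tangency. These results show that many invariants are needed, but they are compatible with a classification by a sequence of real numbers. The recent results exclude such a classification for the space of all diffeomorphisms. Foreman and Gorodetski \cite{FG} ruled out numerical invariants, and Peng \cite{Pe} ruled out countable structures in dimension at least two, as Hjorth \cite{Hj} had done for homeomorphisms of the square. Their proofs use special families of maps with infinitely many fixed points, which lie in a meager set. The generic problem thus remained. Gorodetski \cite[Section 1.1.1]{Q} asked whether the Kupka--Smale diffeomorphisms can be classified by complete invariants, and whether conjugacy is Borel on some open dense or dense $G_\delta$ set.

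Our main result, Theorem~\ref{thm:main}, covers all dimensions at least two and all degrees of smoothness: \emph{for every closed manifold $M$ with $\dim M\ge2$ and every $1\le r\le\infty$ there is a nonempty open set in $\Diff^r(M)$ in which no second category set is classifiable by countable structures.} Hence no residual subset of $\Diff^r(M)$ is classifiable, and in particular the set of Kupka--Smale diffeomorphisms is not (Corollary~\ref{cor:KS}). The open set cannot be taken dense, since structurally stable maps exist. The restriction on the dimension is also necessary, since structurally stable circle diffeomorphisms are open and dense. We complement the theorem by observing that conjugacy is Borel on a dense $G_\delta$ set (Proposition~\ref{prop:borel}), which answers the $G_\delta$ version of the second question above.

The mechanism is the following. Suppose that the unstable manifold of one saddle passes very close to the stable manifold of another without touching it. The width of the gap determines how long certain orbits stay near the second saddle; this is the quantity behind the modulus of Palis. For suitable saddles, narrowing the gap is a $C^r$-small perturbation which does not change the conjugacy class, yet no conjugacy close to the identity undoes it. Inside any prescribed residual set we perform infinitely many such deformations independently, in an order borrowed from the method of Anosov and Katok \cite{AK}. The result is a family indexed by $\R^{\N}$. Parameters whose difference tends to zero give conjugate maps, while each conjugacy class occupies a meager set of parameters. Hjorth's theory of turbulence \cite{Hj} then applies. The open sets in which gaps can be created again and again are built from known persistent non-transversal intersections, going back to Smale \cite{S66}, Williams \cite{W} and Newhouse \cite{N70}. On surfaces with $r=1$ we change the passage time directly instead.

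The article is arranged as follows. Section~\ref{sec:prelim} fixes the notation and collects the results that we quote. Section~\ref{sec:interval} treats interval maps and is independent of the rest. In Section~\ref{sec:classes} we prove Proposition~\ref{prop:borel} and a general criterion for non-classifiability, which we call flexibility. Section~\ref{sec:pert} contains the two perturbation arguments that yield flexibility. In Section~\ref{sec:examples} we construct open sets to which they apply and deduce the main theorem.

\section{Preliminaries}\label{sec:prelim}

A set is \emph{residual} if its complement is meager, and of \emph{second category} if it is not meager. The open ball with center $x$ and radius $\xi$ is denoted by $B(x,\xi)$. We write compositions of maps as products.

Throughout, $M$ is a closed $C^\infty$ manifold of dimension $m\ge2$ with a Riemannian distance $d$, and $1\le r\le\infty$. We put $\D:=\Diff^r(M)$. This is a Polish group in the $C^r$ topology, and we fix a complete metric on it. On the group $\HH$ of homeomorphisms of $M$ we use
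$$\rho(h,k):=\sup_{x\in M}d(h(x),k(x)),\qquad \tilde\rho(h,k):=\rho(h,k)+\rho(h^{-1},k^{-1}).$$
Both metrics give the same Polish group topology, $\tilde\rho$ is complete, and $\rho(hk^{-1},\id)=\rho(h,k)$.

Let $\Mod$ be the Polish space of all structures with universe $\N$ in a countable language, and let $\cong$ denote isomorphism.

\begin{definition}\label{def:inv}
An \emph{invariant} on a set $\G\subset\D$ is a map $\Theta\colon\G\to\Mod$, for some countable language, such that preimages of open sets have the Baire property in $\D$ and $\Theta(f)\cong\Theta(g)$ whenever $f$ and $g$ are conjugate. It is \emph{complete} if $\Theta(f)\cong\Theta(g)$ holds only for conjugate $f,g$. The set $\G$ is \emph{classifiable by countable structures} if it carries a complete invariant.
\end{definition}

This includes Borel assignments of countable groups, rings or graphs. It also includes invariants with values in any Polish space, such as $\R^\N$, because a point is coded by the list of basic open sets containing it. We use one consequence of the theory of turbulence. Here $\R^\N$ has the product topology and $c_0$ is the group of sequences tending to zero.

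\begin{theorem}[Hjorth]\label{thm:hjorth}
Let $Y\subset\R^\N$ be a dense $G_\delta$ set and let $\theta\colon Y\to\Mod$ be a Borel map such that $\theta(\omega)\cong\theta(\omega')$ whenever $\omega-\omega'\in c_0$. Then $\theta$ maps a residual set into a single isomorphism class.
\end{theorem}

For Baire measurable maps defined on all of $\R^\N$ this is \cite[Theorem 3.18]{Hj}, applied to the turbulent action of $c_0$ by translations; see also \cite[Chapter 10]{Gao}. To reduce to that case, use the Jankov--von Neumann theorem \cite[18.1]{Ke} to choose $u(\omega)\in Y\cap(\omega+c_0)$ in a Baire measurable way for $\omega\in Y+c_0$, and extend $\theta\circ u$ by a constant.

By a \emph{sink}, a \emph{source} or a \emph{saddle} we always mean a hyperbolic fixed point. The \emph{basin} of a sink is its stable manifold, and that of a source is its unstable manifold. The continuation of a hyperbolic fixed point $q$ to a nearby map $g$ is written $q_g$. We rely on the following standard facts, for which see \cite{KH,PT,Sh}.

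\begin{enumerate}[(S1)]
\item Compact discs in $W^s(q_g)$ and $W^u(q_g)$ vary continuously with $g$ in the $C^1$ topology. For a sink $a$ the set $\{(g,x):x\in W^s(a_g)\}$ is open, and likewise for sources. For a saddle $q$ of $f$ there are $\sigma>0$ and such discs $W^s_\loc(q_g)$, $W^u_\loc(q_g)$, meeting only at $q_g$, with the following property for $g$ near $f$. A point whose forward (backward) $g$-orbit stays in $\overline{B(q,\sigma)}$ belongs to $W^s_\loc(q_g)$ (to $W^u_\loc(q_g)$).
\item The \emph{Kupka--Smale} diffeomorphisms, whose periodic points are all hyperbolic and have mutually transverse stable and unstable manifolds, form a residual subset of $\D$.
\item A hyperbolic basic set $\Lambda$ has a continuation $\Lambda_g$, and its local unstable manifolds depend continuously on the point and on $g$. Suppose that $o\in\Lambda$ is fixed, $p$ is a saddle with $\dim W^u(p)=\dim W^u(o)$, and $W^u(p)$ crosses $W^s(o)$ transversally. By the inclination lemma, every $z\in W^u(\Lambda)$ is then a limit of points of $W^u(p)$ whose tangent spaces converge to that of the unstable leaf through $z$.
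\end{enumerate}

A compact set $D$ is a \emph{trapping region} for $f$ if $f(D)\subset\Int D$. A set $B$ is \emph{wandering} for $g$ if $g^n(B)\cap B=\emptyset$ for all $n\ne0$. If $B$ is wandering for $g$ and $\phi\in\D$ is the identity outside $B$, then
\begin{equation}\label{e:wander}
(g\phi)^n(x)=g^n(\phi(x)),\quad (g\phi)^{-n}(x)=g^{-n}(x)\qquad(x\in B,\ n\ge1).
\end{equation}

\begin{lemma}\label{lem:wander}
If the $f$-orbit of $z$ meets both a trapping region $D$ and its complement, then some neighborhood of $z$ is wandering for all $g$ near $f$.
\end{lemma}

\begin{proof}
Take $j\ge1$ with $f^{-j}(z)\notin D$ and $f^j(z)\in\Int D$. The point $z$ is not periodic. So for a small closed ball $B$ around $z$ and all $g$ near $f$ we have $g(D)\subset D$, $g^{-j}(B)\cap D=\emptyset$, $g^j(B)\subset D$, and $g^n(B)\cap B=\emptyset$ for $0<n<2j$. For $n\ge 2j$ the set $g^{n-j}(B)$ lies in $D$ and hence misses $g^{-j}(B)$.
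\end{proof}

\section{A classification of generic maps in $\CP$}\label{sec:interval}

Let $CP$ be the set of continuous maps of $I:=[0,1]$ whose periodic points are dense, $\CP$ its closure in the uniform metric, and $C_\lambda\subset CP$ the set of continuous maps preserving Lebesgue measure. In \cite{BCOT} the signs of the numbers $f^n(0)-f^n(1)$ are used to tell conjugacy classes apart. A similar list of signs is generically complete. Put
$$\kappa_0(f):=\big(\sgn(f^i(0)-f^j(0))\big)_{i,j\ge0},\qquad \kappa_1(f):=\big(\sgn(f^j(1)-f^i(1))\big)_{i,j\ge0}.$$

\begin{theorem}\label{thm:interval}
In each of the spaces $\CP$, $CP$ and $C_\lambda$, the maps for which both $0$ and $1$ have dense orbits form a dense $G_\delta$ set. Two such maps $f,g$ are conjugate if and only if $\{\kappa_0(f),\kappa_1(f)\}=\{\kappa_0(g),\kappa_1(g)\}$.
\end{theorem}

\begin{proof}
The three spaces are Baire spaces in which transitive maps are dense, and every map of $CP$ is conjugate by an increasing homeomorphism to a map of $C_\lambda$; see \cite[Section 4.1]{BCOT} and \cite{BT}. Fix a nonempty open interval $J$. The maps for which the orbit of $0$ visits $J$ form an open set. By symmetry, the first assertion follows once we approximate a transitive $f\in C_\lambda$ by such maps within $C_\lambda$.

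Take $x>0$ as small as we wish and $n\ge1$ with $f^n(x)\in J$. Let $\delta=f^i(x)$ be the least of the points $x,\dots,f^{n-1}(x)$. If $\delta=0$, then $f$ itself will do. Otherwise put $g(y):=f(|2y-\delta|)$ on $[0,\delta]$ and $g:=f$ on $[\delta,1]$. Then $g\in C_\lambda$, the distance from $g$ to $f$ is at most $\diam f([0,x])$, and $g^{n-i}(0)=f^n(x)\in J$.

An increasing conjugacy preserves $\kappa_0$ and $\kappa_1$, and a decreasing one interchanges them. Conversely, suppose that $\kappa_0(f)=\kappa_e(g)$ with $e\in\{0,1\}$. Then $f^i(0)\mapsto g^i(e)$ is a strictly monotone bijection between two dense subsets of $I$. It extends to a homeomorphism $h$, and $hf=gh$ by continuity.
\end{proof}

\section{Conjugacy classes in residual sets of diffeomorphisms}\label{sec:classes}

\subsection{Conjugacy is Borel on a residual set}

On the whole of $\D$ conjugacy need not be a Borel relation \cite{FG}. This obstruction disappears generically. The proof adapts an argument of Becker and Kechris \cite[Section 7.1]{BK}.

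\begin{proposition}\label{prop:borel}
There is a dense $G_\delta$ set $\D_0\subset\D$ on which conjugacy is a Borel relation.
\end{proposition}

\begin{proof}
Let $Z(f):=\{h\in\HH:hf=fh\}$. For $V$ in a countable base of $\HH$, the set $\{f\in\D:Z(f)\cap V\ne\emptyset\}$ is analytic and so has the Baire property. Choose a dense $G_\delta$ set $\D_0$ in which all these sets are relatively open. Then $(f,h)\mapsto hZ(f)$ is a Borel map from $\D_0\times\HH$ to the Effros space of closed subsets of $\HH$. Let $s$ be a Borel selector on that space \cite[12.13]{Ke}. On the Borel set $\{(f,h):s(hZ(f))=h\}$ the continuous map $(f,h)\mapsto(f,hfh^{-1})$ is injective. Its image is therefore Borel in $\D_0\times\HH$ \cite[15.1]{Ke}, and it consists of all conjugate pairs.
\end{proof}

\subsection{Flexible sets cannot be classified}

We call $f$ and $g$ \emph{$\eps$-conjugate} if $f=hgh^{-1}$ for some $h\in\HH$ with $\rho(h,\id)\le\eps$. We call them \emph{$\eps$-separated} if they have neighborhoods in $\D$ such that no map of the first is $\eps$-conjugate to a map of the second.

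\begin{definition}\label{def:flex}
Let $(\phi_t)_{t\in[0,1]}$ be a continuous path in $\D$ with $\phi_0=\id$. The path $(f\phi_t)$ is \emph{stably trivial} if there are a neighborhood $\V$ of $f$ and a continuous map $H\colon[0,1]\times\V\to\HH$ such that
$$g\phi_t=H(t,g)\,g\,H(t,g)^{-1}\qquad(t\in[0,1],\ g\in\V).$$
A nonempty open set $\U\subset\D$ is \emph{flexible} if there is $\eps>0$ such that every nonempty open subset of $\U$ contains a stably trivial path whose endpoints are $\eps$-separated.
\end{definition}

Only $\eps$ is required to be uniform. No estimate is imposed on $H$.

\begin{proposition}\label{prop:family}
Let $\V_0$ be a nonempty open subset of a flexible set and let $\G_1\supset\G_2\supset\cdots$ be open dense subsets of $\V_0$. There is a continuous map $F\colon\R^\N\to\V_0$ such that:
\begin{enumerate}
\item $F^{-1}(\G_k)$ is dense for every $k$,
\item $F(\omega)$ and $F(\omega')$ are conjugate whenever $\omega-\omega'\in c_0$,
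\item the preimage of every conjugacy class is meager.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eps$ be the constant of flexibility and let $(s^n)_{n\ge1}$ be a dense sequence in $\R^\N$. We construct numbers $L_n>0$, nonempty open sets $\V_n$, and continuous maps $\Phi_n\colon[0,1]^n\to\D$ and $K_n\colon[0,1]^n\times\V_n\to\HH$ such that $\Phi_n(\mathbf 0)=\id$ and
\begin{equation}\label{e:ind}
g\Phi_n(\mathbf t)=K_n(\mathbf t,g)\,g\,K_n(\mathbf t,g)^{-1}\in\V_0\qquad(\mathbf t\in[0,1]^n,\ g\in\V_n).
\end{equation}
For $\omega\in\R^\N$ let $\pi_n(\omega)\in[0,1]^n$ be the vector whose $i$-th coordinate is the point of $[0,1]$ nearest to $\omega_i/L_i$. We begin with $\Phi_0=K_0=\id$.

Suppose that step $n-1$ is done, and put $\Psi_n:=\Phi_{n-1}(\pi_{n-1}(s^n))$. The set $\V_{n-1}\Psi_n$ is open in $\V_0$, so $g_0\Psi_n\in\G_n$ for some $g_0\in\V_{n-1}$. Since $[0,1]^{n-1}$ is compact, there are an open neighborhood $\W_n$ of $g_0$ and $\delta_n>0$ such that for all $\mathbf t,\mathbf t'\in[0,1]^{n-1}$:
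\begin{enumerate}[(a)]
\item $\overline{\W_n}\subset\V_{n-1}$ and $\W_n\Psi_n\subset\G_n$,
\item $\diam\big(\W_n\Phi_{n-1}(\mathbf t)\big)\le2^{-n}$,
\item for all $g_1,g_2,g_3\in\W_n$ and $v\in\HH$ with $\rho(v,\id)\le\delta_n$,
$$\tilde\rho\big(K_{n-1}(\mathbf t',g_1)\,v\,K_{n-1}(\mathbf t,g_2)^{-1},\ K_{n-1}(\mathbf t',g_3)K_{n-1}(\mathbf t,g_3)^{-1}\big)\le2^{-n}.$$
\end{enumerate}
By flexibility the open set $\W_n\Psi_n$ contains a stably trivial path $(f_n\Psi_n\psi_t)$ with $\eps$-separated endpoints. Let $H$ be its family of conjugacies, and put $\phi^n_t:=\Psi_n\psi_t\Psi_n^{-1}$. Then $f_n\phi^n_t\in\W_n$ for all $t$. For $g$ near $f_n$ define
$$H_n(t,g):=K_{n-1}(\pi_{n-1}(s^n),g\phi^n_t)^{-1}\,H(t,g\Psi_n)\,K_{n-1}(\pi_{n-1}(s^n),g).$$
Read from right to left, the three factors conjugate $g$ to $g\Psi_n$, then to $g\Psi_n\psi_t=g\phi^n_t\Psi_n$, and then to $g\phi^n_t$. By continuity we can choose an open neighborhood $\V_n$ of $f_n$ and a number $L_n$ such that:
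\begin{enumerate}[(a),start=4]
\item $\V_n\phi^n_t\subset\W_n$ for all $t\in[0,1]$,
\item no map of $\V_n\Psi_n$ is $\eps$-conjugate to a map of $\V_n\phi^n_1\Psi_n$,
\item $\rho(H_n(t,g),H_n(t',g))\le\delta_n$ if $g\in\V_n$ and $|t-t'|\le1/L_n$.
\end{enumerate}
The maps
$$\Phi_n(\mathbf t,t):=\phi^n_t\Phi_{n-1}(\mathbf t),\qquad K_n(\mathbf t,t,g):=K_{n-1}(\mathbf t,g\phi^n_t)H_n(t,g)$$
satisfy \eqref{e:ind}, and the induction is complete.

We abbreviate $\Phi_n(\pi_n(\omega))$ to $\Phi_n(\omega)$, and similarly for $K_n$. By (d) and (a),
$$\V_n\Phi_n(\omega)\subset\W_n\Phi_{n-1}(\omega)\subset\overline{\W_n}\,\Phi_{n-1}(\omega)\subset\V_{n-1}\Phi_{n-1}(\omega).$$
By (b) these sets shrink to a single map, which we call $F(\omega)$. The map $f:=F(0)$ lies in every $\V_n$. Hence $f\Phi_n(\omega)\to F(\omega)$ uniformly in $\omega$, and $F$ is continuous.

\emph{(1)} For $n\ge k$ we have $F(s^n)\in\W_n\Psi_n\subset\G_k$, and these points $s^n$ are dense.

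\emph{(2)} The homeomorphism $C_n:=K_n(\omega',f)K_n(\omega,f)^{-1}$ conjugates $f\Phi_n(\omega)$ to $f\Phi_n(\omega')$. Let $t,t'$ be the last coordinates of $\pi_n(\omega),\pi_n(\omega')$. Then
$$C_n=K_{n-1}(\omega',f\phi^n_{t'})\,v\,K_{n-1}(\omega,f\phi^n_t)^{-1},\qquad v:=H_n(t',f)H_n(t,f)^{-1}.$$
For large $n$ we have $|\omega_n-\omega'_n|\le1$, so $\rho(v,\id)\le\delta_n$ by (f), and $\tilde\rho(C_n,C_{n-1})\le2^{-n}$ by (c). Thus $C_n$ converges in $\HH$, and its limit conjugates $F(\omega)$ to $F(\omega')$.

\emph{(3)} Fix $g\in\D$ and cover $\HH$ by countably many sets $V_j$ of $\rho$-diameter at most $\eps$. The preimage of the class of $g$ is the union of the sets
$$E_j:=\{\omega:F(\omega)=hgh^{-1}\text{ for some }h\in V_j\},$$
and any two maps of $F(E_j)$ are $\eps$-conjugate. Suppose that some $E_j$ is dense in a basic open set $O$. Choose $n$ such that $s^n\in O$ and $O$ does not restrict the $n$-th coordinate. Replacing this coordinate of $s^n$ by $0$ and by $L_n$, we get two points of $O$ which $F$ sends into the open sets $\V_n\Psi_n$ and $\V_n\phi^n_1\Psi_n$ respectively. So $F(E_j)$ meets both sets, contrary to (e). Hence every $E_j$ is nowhere dense.
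\end{proof}

\begin{theorem}\label{thm:criterion}
Let $\U$ be flexible, and let $\Theta$ be an invariant on a set $\G$ such that $\G\cap\U$ is of second category. Then $\G$ contains uncountably many pairwise non-conjugate maps whose invariants are all isomorphic.
\end{theorem}

\begin{proof}
By the Baire property there are a nonempty open set $\V_0\subset\U$ and a decreasing sequence of open dense sets $\G_k\subset\V_0$ such that $\bigcap_k\G_k\subset\G$ and $\Theta$ is continuous on $\bigcap_k\G_k$. Take $F$ from Proposition~\ref{prop:family}. By (1) the set $Y:=\bigcap_kF^{-1}(\G_k)$ is a dense $G_\delta$, and by (2) Theorem~\ref{thm:hjorth} applies to $\Theta\circ F|_Y$. So the isomorphism type of $\Theta(F(\omega))$ is constant on a residual subset of $Y$. By (3) the image of this subset under $F$ meets uncountably many conjugacy classes.
\end{proof}

\section{Perturbations which yield flexibility}\label{sec:pert}

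\subsection{Perturbations in the basin of a sink}

For a compact set $S\subset M$ let $\PP_S$ be the space of pairs $(g,g')\in\D^2$ which agree outside $S$. Let $\PP^+_S$ consist of the pairs having a common sink outside $S$ whose basin contains $S$, both for $g$ and for $g'$. Define $\PP^-_S$ in the same way with a source.

\begin{lemma}\label{lem:sink}
The sets $\PP^\pm_S$ are open in $\PP_S$. On each of them there is a continuous map $H$ into $\HH$ with $g'=H(g,g')\,g\,H(g,g')^{-1}$.
\end{lemma}

\begin{proof}
Fix a pair in $\PP^+_S$ and $\eta>0$. In a suitable chart choose a closed ball $N$ around the sink, disjoint from $S$ and with $\diam N<\eta$, which the two maps contract into its interior. Choose $j$ such that the $j$-th iterates of both maps send $S$ into $\Int N$. These properties hold for all nearby pairs $(g,g')\in\PP_S$, which proves openness.

For such a pair put $H_n:=(g')^ng^{-n}$. With $y=g^{-n-1}(x)$ we have $H_n(x)=(g')^n(g(y))$ and $H_{n+1}(x)=(g')^n(g'(y))$. If these points differ, then $y\in S$. As $g(S)=g'(S)$, both points then lie in $(g')^{n+1}(S)$, which is contained in $N$ for $n\ge j$. So the sequence $(H_n(x))_{n\ge j}$ is either constant or contained in $N$, and $\rho(H_n,H_j)\le\eta$ for $n\ge j$. By symmetry the same holds for the inverses. Therefore $H_n$ converges in $\HH$, locally uniformly on $\PP^+_S$. The limit $H$ is continuous in the pair, and $H_{n+1}g=g'H_n$ gives $Hg=g'H$.

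For $\PP^-_S$ use $H_n:=(g')^{-n}g^n$. If $H_n(x)\ne H_{n+1}(x)$, then $g^n(x)\in S$ and both points lie in $(g')^{-n}(S)$. The rest of the argument is unchanged.
\end{proof}

We say that a saddle $q$ \emph{drains into} a sink $a$ if $W^u(q)\setminus\{q\}\subset W^s(a)$. We then write $A_g:=W^s(a_g)$.

\begin{lemma}\label{lem:drain}
Let $q$ drain into $a$ for $f$. There is a neighborhood $O$ of $q$ such that $O\setminus A_g\subset W^s_\loc(q_g)$ for all $g$ near $f$.
\end{lemma}

\begin{proof}
Otherwise there are $g_k\to f$ and $x_k\to q$ with $x_k\notin A_{g_k}\cup W^s_\loc(q_{g_k})$. Let $y_k$ be the first $g_k$-iterate of $x_k$ outside the ball $\overline{B(q,\sigma)}$ of (S1). The number of iterates needed tends to infinity. So a limit point $y$ of $(y_k)$ differs from $q$, and $f^{-n}(y)$ lies in that ball for all $n\ge1$. Thus $y\in W^u(q)\setminus\{q\}\subset A_f$. Then $y_k\in A_{g_k}$ for infinitely many $k$, a contradiction.
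\end{proof}

Applying iterates of the map, we obtain three consequences. First, $q_g$ drains into $a_g$ for all $g$ near $f$. Second, $W^s(q)$ is an embedded submanifold. Third, every point of $W^s(q)$ has a neighborhood which is contained in $A_g\cup W^s(q_g)$ for all $g$ near $f$.

\subsection{Removable heteroclinic points}

Consider the following condition on a diffeomorphism $f$. It is $C^1$-open by Lemma~\ref{lem:drain}.
\begin{itemize}
\item[$(*)$] A saddle $q$ drains into a sink $a$. For $f^{-1}$, a saddle $p$ drains into a sink $b$, which is thus a source of $f$. Some trapping region of $f$ contains $q$ and not $p$.
\end{itemize}
Put $R_g:=W^u(b_g)$. By a \emph{heteroclinic point} of $g$ we mean a point of $W^u(p_g)\cap W^s(q_g)$. A heteroclinic point of $f$ is \emph{removable} if it has a neighborhood $O$ such that $f$ is a limit in $\D$ of maps without heteroclinic points in $O$. Iterates of a removable point are removable.

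\begin{proposition}\label{prop:hetero}
Let $\U\subset\D$ be a nonempty open set on which $(*)$ holds, with $a,b,p,q$ depending continuously on the map. If the maps having a removable heteroclinic point are dense in $\U$, then $\U$ contains a flexible set.
\end{proposition}

\begin{proof}
Let $a,p,q$ without subscripts be the fixed points of one chosen map of $\U$. By (S1) and Lemma~\ref{lem:drain} we can choose $\eps>0$ with $d(a,q)>4\eps$ and then shrink $\U$ around this map, so that for every $g\in\U$:
\begin{enumerate}[(i)]
\item $a_g,p_g,q_g$ are at distance less than $\eps$ from $a,p,q$,
\item forward $g$-orbits in $B(q,3\eps)$ converge to $q_g$, and backward $g$-orbits in $B(p,3\eps)$ converge to $p_g$,
\item $B(p,3\eps)\setminus R_g$ lies in the interior of the disc $W^u_\loc(p_g)$.
\end{enumerate}
We show that $\U$ is now flexible. Let $\V\subset\U$ be nonempty and open.

\smallskip
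\noindent\textbf{I. The path.} Take $f\in\V$ with a removable heteroclinic point $z$. Passing to a backward iterate, we may assume that $z\in B(p,2\eps)$. By Lemmas~\ref{lem:wander} and~\ref{lem:drain} there is a small closed coordinate ball $B\subset B(p,2\eps)$ around $z$ such that, for all $g$ near $f$, the ball $B$ is wandering and
\begin{equation}\label{e:PQ}
B\setminus R_g=B\cap W^u(p_g),\qquad B\setminus A_g=B\cap W^s(q_g).
\end{equation}
Since $z$ is removable, we may also assume that $f$ lies in the closure of the open set $\{g:B\subset A_g\cup R_g\}$. Fix a smooth function $\chi$ supported in $\Int B$ and equal to $1$ near $z$.

Choose a Kupka--Smale map $g$ close to $f$ with $B\subset A_g\cup R_g$. Denote the two sets in \eqref{e:PQ} by $P$ and $Q$. They are compact and disjoint, and by (S1) they contain points $x\in P$ and $y\in Q$ close to $z$. Let $\phi_t$ be the flow of the vector field $X:=\chi\cdot(y-x)$, and put $g_t:=g\phi_t$. If $g$ is close enough to $f$, then $\phi_1(x)=y$ and $g_t\in\V$ for all $t\in[0,1]$. By \eqref{e:wander},
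\begin{equation}\label{e:PQt}
\begin{split}
B\setminus R_{g_t}&=B\cap W^u(p_{g_t})=P,\\
B\setminus A_{g_t}&=B\cap W^s(q_{g_t})=\phi_t^{-1}(Q).
\end{split}
\end{equation}
Let $t_*\in(0,1]$ be the first time at which $\phi_t(P)$ meets $Q$. The required path is $(g_t)_{0\le t\le T}$, reparametrized by $[0,1]$, with $T<t_*$ close to $t_*$.

\smallskip
\noindent\textbf{II. The path is stably trivial for every $T<t_*$.} The compact set $P_T:=\bigcup_{0\le t\le T}\phi_t(P)$ misses $Q$. Take a smooth function $\zeta$ equal to $1$ near $P_T$ and to $0$ near $Q$. Let $\alpha_t$ be the flow of $\zeta X$. The support $S$ of this field lies in $B\setminus Q\subset A_g$, and $\alpha_t(S)=S$. By \eqref{e:wander} we get $(g,g\alpha_t)\in\PP^+_S$.

For $0\le t\le T$ the maps $\alpha_t$ and $\phi_t$ agree on a fixed open neighborhood $O$ of $P$. So they agree outside the compact set $S':=B\setminus O\subset R_g$. By \eqref{e:wander} we get $(g\alpha_t,g\phi_t)\in\PP^-_{S'}$.

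By Lemma~\ref{lem:sink} and the compactness of $[0,T]$, both memberships persist when $g$ is replaced by any map in a neighborhood of $g$. The product of the two conjugacies given by that lemma is the family required in Definition~\ref{def:flex}.

\smallskip
\noindent\textbf{III. The maps $g$ and $g_T$ are $\eps$-separated for $T$ close to $t_*$.} Suppose that this fails along a sequence $T_k\uparrow t_*$. By \eqref{e:PQt} each $g_{T_k}$ satisfies the open condition $B\subset A\cup R$. So there are maps $u_k\to g$ and $v_k\to v:=g_{t_*}$ in $\U$ and homeomorphisms $h_k$ with
$$u_k=h_kv_kh_k^{-1},\qquad\rho(h_k,\id)\le\eps,\qquad B\subset A_{v_k}\cup R_{v_k}.$$
By (i) and (ii), $h_k$ sends $p_{v_k}$ to $p_{u_k}$ and $q_{v_k}$ to $q_{u_k}$, and hence it matches their stable and unstable manifolds. Since $u_k^nh_k=h_kv_k^n$, we also have
\begin{equation}\label{e:shadow}
e_k\to e,\ \ h_k(e_k)\to w\quad\Longrightarrow\quad d(g^n(w),v^n(e))\le\eps\ \text{ for all }n\in\Z.
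\end{equation}

Pick $z'\in P\cap\phi_{t_*}^{-1}(Q)$. It is a heteroclinic point of $v$. It lies in $\Int B$, because $\phi_{t_*}$ is the identity on $\partial B$ and $P\cap Q=\emptyset$. Choose $z_k\in B\cap W^u(p_{v_k})$ with $z_k\to z'$. Passing to a subsequence, let $w_k:=h_k(z_k)\to w\in B(p,3\eps)$. By \eqref{e:shadow}, (i) and (ii), $w$ is a heteroclinic point of $g$. By (iii), $w_k\in W^u_\loc(p_{u_k})$, and $w$ is an interior point of $W^u_\loc(p_g)$.

As $g$ is Kupka--Smale, the intersection at $w$ is transverse. So $u_k$ has heteroclinic points $w'_k\in W^u_\loc(p_{u_k})$ with $w'_k\to w$. Join $w_k$ to $w'_k$ inside $W^u_\loc(p_{u_k})$ by paths $J_k$ which shrink to $w$. The connected set $h_k^{-1}(J_k)\subset W^u(p_{v_k})$ contains the point $z_k\in B$. It also contains a heteroclinic point of $v_k$, which cannot lie in $B$. Hence it contains a point $e_k\in\partial B$. We may assume that $e_k\to e\in\partial B$.

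Since $e_k\notin R_{v_k}$, we have $e\notin R_v$, that is, $e\in P$. Then $\phi_{t_*}(e)=e\notin Q$, so $e\in A_v$ by \eqref{e:PQt}. On the other hand $h_k(e_k)\to w$. Applying \eqref{e:shadow} to $(z_k)$ and to $(e_k)$, we get $d(v^n(z'),v^n(e))\le2\eps$ for all $n$. Letting $n\to\infty$ gives $d(q_v,a_v)\le2\eps$. By (i) this contradicts $d(a,q)>4\eps$.
\end{proof}

\subsection{Delaying orbits in the $C^1$ topology}

For surfaces and $r=1$ we use a different perturbation. It rests on the familiar fact that $C^1$-small changes of the derivative can add up along a long orbit segment; compare the use of distortion in \cite{BCW}. Write
$$W^u_\eps(x):=\{w:d(f^{-n}(w),f^{-n}(x))\le\eps\text{ for all }n\ge0\}.$$

\begin{proposition}\label{prop:C1}
Let $m=2$, $r=1$ and $\eps>0$. Let $\U\subset\D$ be a nonempty open set with a continuously varying saddle $q$ which has positive eigenvalues and drains into a sink $a$. Suppose that for every $f\in\U$ there are:
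\begin{enumerate}[(a)]
\item a trapping region $D$ containing $q$,
\item an open set $N\ni a$ with $\overline N\subset A_f$ which contains the closed $\eps$-neighborhood of $f(N)$,
\item a continuous family of arcs $\gamma_u\colon[-1,1]\to(A_f\cup W^s(q))\setminus D$, $u\in[0,1]$, such that $\gamma_1$ meets $W^s(q)$, $\gamma_u(s)\in A_f$ if $u=0$ or $|s|\ge\frac12$, and $W^u_\eps(\gamma_u(s))\subset\gamma_u$ if $|s|\le\frac12$.
\end{enumerate}
Then $\U$ is flexible.
\end{proposition}

\begin{proof}
Let $\V\subset\U$ be nonempty and open. Since $r=1$, some $f\in\V$ is linear near $q$ in a smooth chart. After rescaling the chart, $f(x,y)=(\nu x,\mu y)$ on $[-1,1]^2$, where $0<\nu<1<\mu$. We may also assume that the rectangle $Z:=[-1,1]\times[-\mu,\mu]$ lies in $D\setminus N$ and, by Lemma~\ref{lem:drain}, that all its points with $y\ne0$ lie in $A_f$.

\smallskip
\noindent\textbf{I. The slowest point of an arc.} For $w\in A_f$ let $\tau(w)$ be the least $n\ge0$ with $f^n(w)\in N$. By (b), $\tau$ is bounded on a set if and only if the closure of that set lies in $A_f$. Let $u_*>0$ be the least $u$ with $\gamma_u\not\subset A_f$. Take $u_k\uparrow u_*$ with $u_k<u_*$, and let $z_k$ be a point where $\tau$ attains its maximum on $\gamma_{u_k}$. Then $\tau(z_k)\to\infty$. By (c), for large $k$ we have $z_k=\gamma_{u_k}(s)$ with $|s|<\frac12$, and therefore
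\begin{equation}\label{e:max}
W^u_\eps(z_k)\subset A_f\quad\text{and}\quad\tau\le\tau(z_k)\text{ on }W^u_\eps(z_k).
\end{equation}
Along a subsequence $z_k\to z\in W^s(q)\setminus D$. Reflecting the coordinates and passing to a further subsequence, we find $n_0\ge0$ with
$$f^{n_0}(z)=(\xi,0),\quad 0<\xi<\nu,\qquad f^{n_0}(z_k)=(\xi_k,\eta_k),\quad\eta_k>0.$$
Put $E:=[-1,1]\times[1,\mu]$ and $C:=\max_E\tau$. Let $\ell_k$ be the least integer with $\mu^{\ell_k}\eta_k\ge1$. Then
\begin{equation}\label{e:time}
\tau(z_k)\le n_k:=n_0+\ell_k+C.
\end{equation}

\noindent\textbf{II. The path.} Take a large integer $j>C+2$ and put $\theta:=(C+2)(\log\mu)/j$. Let $\chi_1,\chi_2$ be smooth functions with values in $[0,1]$ as follows. The function $\chi_1$ has compact support in $(0,\xi/\nu)$ and equals $1$ near $[\nu^j\xi,\xi]$. The function $\chi_2$ has compact support in $(0,\infty)$, equals $1$ on $[\mu^{-1},\mu^j]$, and satisfies $|s\chi_2'(s)|\le1$. Let $\phi_t$ be the flow of
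$$-\theta\,\chi_1(x)\,\chi_2(y/\eta_k)\,y\,\frac{\partial}{\partial y},$$
and let $S\subset Z$ be the support of this field. Its $y$-derivative is at most $2\theta$ in absolute value. For fixed $j$, the field and its $x$-derivative tend to zero as $k\to\infty$. So if first $j$ and then $k$ are large, we have $f\phi_t\in\V$ for all $t\in[0,1]$.

As $k\to\infty$, the set $S$ converges to a compact subset of $(0,\xi/\nu)\times\{0\}$. This limit misses the compact set $\{a\}\cup\bigcup_{n\ge0}f^n(E)\subset A_f$. It also misses the points $f^i(z)$ with $0\le i<n_0$, since otherwise the first coordinate of $f^{n_0}(z)$ would be less than $\xi$. Hence for large $k$ the set $S$ misses $\bigcup_{n\ge0}f^n(E)$ and the points $f^i(z_k)$ with $0\le i<n_0$. Fix such a $k$, so large that also $\ell_k>j$ and $\chi_1(\nu^i\xi_k)=1$ for $0\le i\le j$.

On $[-1,1]\times(0,1)$ the map $f\phi_t$ multiplies $y$ by a factor between $\mu e^{-\theta}>1$ and $\mu$. So every orbit starting in $S$ reaches $E$, and from then on it is an orbit of $f$. Thus $(f,f\phi_t)\in\PP^+_S$ for all $t\in[0,1]$. By Lemma~\ref{lem:sink} the path $(f\phi_t)$ is stably trivial.

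\smallskip
\noindent\textbf{III. Its endpoints are $\eps$-separated.} Put $g:=f\phi_1$. We have $g^{n_0}(z_k)=(\xi_k,\eta_k)$. Each of the next $j$ iterates multiplies $y$ by exactly $\mu e^{-\theta}$, and later iterates in $[-1,1]^2$ multiply it by at most $\mu$. Since $e^{-j\theta}=\mu^{-C-2}$, the second coordinate is at most $\mu^{\ell_k-1}\eta_k<1$ at all times from $n_0$ to $n_k+1$. In particular
\begin{equation}\label{e:late}
g^{n_k+1}(z_k)\notin N.
\end{equation}
Suppose that $f$ and $g$ are not $\eps$-separated. As in \eqref{e:shadow}, we obtain a point $w$ with $d(f^n(w),g^n(z_k))\le\eps$ for all $n\in\Z$. The backward $f$-orbit of $z_k$ avoids $D\supset S$, so it is also its backward $g$-orbit. Hence $w\in W^u_\eps(z_k)$. By \eqref{e:max} and \eqref{e:time} we get $f^{n_k}(w)\in N$. Then $g^{n_k+1}(z_k)\in N$ by (b), which contradicts \eqref{e:late}.
\end{proof}

\section{Existence of flexible sets}\label{sec:examples}

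\subsection{Blocks}

We build compactly supported $C^\infty$ diffeomorphisms of $\R^m$, and we regard them as diffeomorphisms of $M$ through a chart. A \emph{block} is an orientation-preserving $C^\infty$ embedding $G\colon D\to\R^m$ of a smooth closed ball $D\subset\R^m$. Its \emph{entrance} is $\Int D\setminus G(D)$ and its \emph{exit} is $\Int G(D)\setminus D$. The inverse of a block is a block, with entrance and exit interchanged.

We use the disc theorem \cite[Section 8.3]{Hi} in the following form. For $m\ge2$, finitely many blocks with pairwise disjoint domains and pairwise disjoint images have a common extension to a diffeomorphism, which can be compactly supported in any open round ball containing all these sets.

Given several blocks $G_i\colon D_i\to\R^m$, translate them so that the sets $D_i\cup G_i(D_i)$ are disjoint. To \emph{connect} $G_i$ to $G_j$ means to add a block which maps a small ball in the exit of $G_i$ into the entrance of $G_j$. The domains and the images remain disjoint, so the disc theorem still applies. In this way a piece of unstable manifold in the exit of $G_i$ can be put in any local position relative to a piece of stable manifold in the entrance of $G_j$.

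A family to which the disc theorem applies can also be \emph{enclosed} in one trapping block. Let $e$ be a point outside all the images, and let $D$ be a large round ball centered at $0$. Choose a diffeomorphism $\Omega$ supported in $\Int D$ which equals $x\mapsto G_i(2x)$ on each $\frac12D_i$ and maps a small ball in $\Int D\setminus\frac12D$ onto a ball around $e$. Then $x\mapsto\Omega(x/2)$ is a block $D\to\Int D$ which extends every $G_i$ and has $e$ in its entrance.

We need three kinds of blocks.

\smallskip
\noindent\emph{The block $\mathsf S_k$, $1\le k\le m-1$.} On $\R^{k+1}\times\R^{m-k-1}$ consider
$$V(x,y):=\tfrac14(|x|^2-1)^2-\tfrac1{10}x_1+\tfrac12|y|^2.$$
Let $\mathsf S_k$ be the time-one map of $-\nabla V$ on the ball of radius $2$, which is a trapping region. The critical points of $V$ lie on the $x_1$-axis, at the three roots of $s^3-s=\frac1{10}$. The one near $1$ is a sink $a$. The one near $-1$ is a saddle $q$ with positive eigenvalues and $\dim W^u(q)=k$. At the one near $0$ the value of $V$ exceeds $V(q)$. Since $V$ decreases along orbits, $q$ drains into $a$. The part of the axis between $-2$ and $q$ lies in $W^s(q)$, so $W^s(q)$ meets the entrance.

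In the inverse block $\mathsf S_{m-1}^{-1}$ we denote these two points by $p$ and $b$. Here $W^u(p)$ is a curve which meets the exit.

\smallskip
\noindent\emph{The block $\mathsf P$.} By Plykin's construction (\cite{Pl}, \cite[Section 17.2]{KH}) there is a smooth embedding $\Pi$ of the closed unit disc into its interior with a one-dimensional mixing hyperbolic attractor $\Lambda$ whose basin contains the boundary circle. Passing to an iterate, we assume that $\Pi$ preserves orientation and fixes a point $o\in\Lambda$. Let $\mathsf P$ be the inverse of the block $(x,y)\mapsto(\Pi(x),2y)$ defined on the unit ball of $\R^2\times\R^{m-2}$. A normally hyperbolic Plykin set is used in a similar way by Asaoka \cite{As}.

For $\mathsf P$ the set $\Lambda$ is a basic set whose unstable manifolds are curves. They foliate an open subset of the plane $\R^2\times\{0\}$ which meets the exit. If $m\ge3$, then $W^s(o)$ is a hypersurface which meets the entrance, at points of the form $(o,y)$.

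\smallskip
\noindent\emph{The block $\mathsf H$, for $m=2$.} This is the affine Smale horseshoe with contraction $\frac25$ and expansion $\frac52$, defined on a small neighborhood of the square. Its stable and unstable Cantor sets have thickness $2$. It has a fixed point whose stable manifold meets the entrance and whose unstable manifold meets the exit.

\subsection{Manifolds of dimension at least three}

\begin{proposition}\label{prop:dim3}
If $m\ge3$ and $1\le r\le\infty$, then $\D$ contains a flexible set.
\end{proposition}

\begin{proof}
Connect $\mathsf S_{m-1}^{-1}$ to $\mathsf P$ so that the curve $W^u(p)$ crosses $W^s(o)$ transversally. In the exit of $\mathsf P$ take a topological embedding $\Gamma\colon[-1,1]^2\to\R^2\times\{0\}$ whose horizontal arcs lie in the unstable manifolds of the points of a short stable arc in $\Lambda$. Connect $\mathsf P$ to $\mathsf S_2$ so that $W^s(q)$, which has dimension $m-2$, crosses the plane transversally at $\Gamma(0,0)$. The disc theorem gives a diffeomorphism which satisfies $(*)$, the trapping region being the domain $D$ of $\mathsf S_2$. Let $\U$ be a small neighborhood of it and let $f\in\U$.

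By (S3) there is a continuous map $\Gamma_f\colon[-1,1]^2\to W^u(\Lambda_f)$ uniformly close to $\Gamma$. By the stability of the Brouwer degree, its image meets $W^s(q_f)$ at a point $z\notin D$. By Lemma~\ref{lem:wander} the point $z$ lies in the interior of a wandering ball $B$. By (S3) there are points $x\in W^u(p_f)$ arbitrarily close to $z$. Take $\phi$ supported in $B$ and $C^\infty$-close to the identity with $\phi(x)=z$. By \eqref{e:wander}, $x$ is a heteroclinic point of $f\phi$.

Since $\dim W^u(p)+\dim W^s(q)=m-1$, the Kupka--Smale maps of $\U$ have no heteroclinic points. So every heteroclinic point is removable, and Proposition~\ref{prop:hetero} applies.
\end{proof}

\subsection{Surfaces}

For $r\ge2$ we need the persistence of tangencies, in the form given in \cite[Section 6.1]{PT}; see also \cite{N70,N79}.

\begin{theorem}[Newhouse]\label{thm:newhouse}
Let a $C^\infty$ surface diffeomorphism $G$ have basic sets of saddle type $\Lambda^1,\Lambda^2$ with fixed points $o^i\in\Lambda^i$. Suppose that $W^u(o^1)$ has a quadratic tangency with $W^s(o^2)$, and that the product of the thicknesses of the Cantor sets $\Lambda^1\cap W^s(o^1)$ and $\Lambda^2\cap W^u(o^2)$ exceeds $1$. Then $G$ lies in the closure of a $C^2$-open set in which every map $f$ has a tangency between a leaf of $W^u(\Lambda^1_f)$ and a leaf of $W^s(\Lambda^2_f)$.
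\end{theorem}

\begin{proposition}\label{prop:dim2}
If $m=2$ and $2\le r\le\infty$, then $\D$ contains a flexible set.
\end{proposition}

\begin{proof}
Take two copies $\mathsf H^1,\mathsf H^2$ of $\mathsf H$, with horseshoes $\Lambda^i$ and fixed points $o^i$. Connect $\mathsf H^2$ to $\mathsf S_1$ so that $W^u(o^2)$ crosses $W^s(q)$ transversally. Enclose the result in a trapping block with domain $D$ whose entrance meets $W^s(o^2)$. Connect $\mathsf H^1$ to this block so that $W^u(o^1)$ has a quadratic tangency with $W^s(o^2)$. Finally connect $\mathsf S_1^{-1}$ to $\mathsf H^1$ so that $W^u(p)$ crosses $W^s(o^1)$ transversally.

The resulting diffeomorphism $G$ satisfies $(*)$, and $D$ contains $\Lambda^2$ and misses $\Lambda^1$. Intersect the open set of Theorem~\ref{thm:newhouse} with a $C^2$-neighborhood of $G$ in which these properties and both transverse crossings persist. The $C^r$ maps in the intersection form a nonempty open set $\U\subset\D$.

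Let $f\in\U$ be of class $C^\infty$ and let $z$ be a point of tangency between $W^u(\Lambda^1_f)$ and $W^s(\Lambda^2_f)$. By Lemma~\ref{lem:wander} it lies in the interior of a wandering ball. By (S3), applied to $f$ and to $f^{-1}$, there are $x\in W^u(p_f)$ and $y\in W^s(q_f)$ arbitrarily close to $z$ whose tangent lines are arbitrarily close to each other. Cutting off an affine map close to the identity, we get $\phi$ which is supported in that ball, is $C^\infty$-close to the identity, and sends $x$ with its line to $y$ with its line. By \eqref{e:wander} the map $g:=f\phi$ has a tangency between $W^u(p_g)$ and $W^s(q_g)$ at $x$. A further small change of $\phi$ makes this tangency quadratic.

By Lemma~\ref{lem:drain} both curves are embedded. So in a small wandering chart around $x$, with coordinates $(s,t)$, they are exactly the graph of a function $t=\varphi(s)\ge0$ and the line $t=0$. Let $\psi$ be supported in the chart and equal to a small upward translation on a fixed neighborhood of $x$. By \eqref{e:wander} the map $g\psi$ has no heteroclinic point in this neighborhood. Thus $x$ is removable for $g$. As $C^\infty$ maps are dense in $\U$, Proposition~\ref{prop:hetero} applies.
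\end{proof}

\begin{proposition}\label{prop:dim2C1}
If $m=2$ and $r=1$, then $\D$ contains a flexible set.
\end{proposition}

\begin{proof}
Now $\Lambda$ is a repeller of $\mathsf P$. In the exit of $\mathsf P$ choose a small square $Z=[-1,1]^2$, with smooth coordinates $(s,y)$, which lies in the basin of $\Lambda$ and in which the unstable leaves have slope less than $\frac1{100}$ in absolute value. By Lemma~\ref{lem:drain} we can connect $\mathsf P$ to $\mathsf S_1$ so that $Z\cap W^s(q)$ is the arc of the parabola $y=8s^2$ in $Z$, and the rest of $Z$ lies in the basin of $a$. Let $G$ be the resulting diffeomorphism. We check the hypotheses of Proposition~\ref{prop:C1} for a small neighborhood $\U$ of $G$ and a small $\eps$.

For (a) take the domain $D$ of $\mathsf S_1$, which misses $Z$. For (b) take a small ball around $a$ in a chart where $G$ is a contraction.

For $f\in\U$ the unstable manifolds of $\Lambda_f$ still foliate $Z$ with the same bound on the slope. Let $\gamma_u$ be the leaf in $Z$ through $(0,(2u-1)/10)$, parametrized by $s$. By Lemma~\ref{lem:drain} we have $Z\subset A_f\cup W^s(q_f)$. The compact subset of $Z$ where $|s|\ge\frac12$ or $y\le-\frac1{20}$ lies in $A_f$, and it contains $\gamma_0$. The arc $\gamma_1$ lies in the strip $\frac1{20}\le y\le\frac15$, so it crosses the continuation of the parabola.

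Finally, apply the unstable manifold theorem near $\Lambda_f$ after a fixed number of backward iterates. It shows that for $x\in Z$ the set $W^u_\eps(x)$ lies in an arc of the leaf through $x$ whose length tends to zero with $\eps$, uniformly in $x$ and in $f\in\U$. For small $\eps$ this gives the last condition of (c).
\end{proof}

\subsection{No residual set of diffeomorphisms can be classified}

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of dimension at least two and let $1\le r\le\infty$. There is a nonempty open set $\U\subset\Diff^r(M)$ such that no set $\G$ with $\G\cap\U$ of second category is classifiable by countable structures. More precisely, every invariant on such a set takes isomorphic values at uncountably many pairwise non-conjugate maps.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:dim3}, \ref{prop:dim2} and~\ref{prop:dim2C1} there is a flexible set $\U$. Apply Theorem~\ref{thm:criterion}.
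\end{proof}

Together with (S2) this gives

\begin{corollary}\label{cor:KS}
Under the same assumptions, no residual subset of $\Diff^r(M)$ is classifiable by countable structures, and none has a complete Baire measurable invariant with values in a Polish space. This applies in particular to the set of Kupka--Smale diffeomorphisms.
\end{corollary}

All our deformations are supported in the basins of sinks and sources. We do not know what happens for generic volume-preserving diffeomorphisms, which have neither, and which are the closest smooth relatives of the maps classified in Theorem~\ref{thm:interval}.

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov, A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{As} M. Asaoka, \emph{Hyperbolic sets exhibiting $C^1$-persistent homoclinic tangency for higher dimensions}, Proc. Amer. Math. Soc. \textbf{136} (2008), 677--686.

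\bibitem{BK} H. Becker, A. S. Kechris, \emph{The descriptive set theory of Polish group actions}, Cambridge University Press, 1996.

\bibitem{BCOT} J. Bobok, J. \v Cin\v c, P. Oprocha, S. Troubetzkoy, \emph{Interval maps with dense periodicity}, arXiv:2402.05638.

\bibitem{BT} J. Bobok, S. Troubetzkoy, \emph{Typical properties of interval maps preserving the Lebesgue measure}, Nonlinearity \textbf{33} (2020), 6461--6479.

\bibitem{BCW} C. Bonatti, S. Crovisier, A. Wilkinson, \emph{The $C^1$ generic diffeomorphism has trivial centralizer}, Publ. Math. IH\'ES \textbf{109} (2009), 185--244.

\bibitem{BV} H. Bruin, B. Vejnar, \emph{Classification of one dimensional dynamical systems by countable structures}, J. Symb. Log. \textbf{88} (2023), 562--578.

\bibitem{Q} J. Buzzi, N. Chandgotia, M. Foreman, S. Gao, F. Garc\'ia-Ramos, A. Gorodetski, F. Le Ma\^itre, F. Rodr\'iguez-Hertz, M. Sabok, \emph{Open questions in descriptive set theory and dynamical systems}, arXiv:2305.00248.

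\bibitem{FG} M. Foreman, A. Gorodetski, \emph{Anti-classification results for smooth dynamical systems. Preliminary report}, arXiv:2206.09322.

\bibitem{FW} M. Foreman, B. Weiss, \emph{An anti-classification theorem for ergodic measure preserving transformations}, J. Eur. Math. Soc. \textbf{6} (2004), 277--292.

\bibitem{Gao} S. Gao, \emph{Invariant descriptive set theory}, CRC Press, 2009.

\bibitem{Hi} M. W. Hirsch, \emph{Differential topology}, Springer, 1976.

\bibitem{Hj} G. Hjorth, \emph{Classification and orbit equivalence relations}, Math. Surveys Monogr. \textbf{75}, Amer. Math. Soc., 2000.

\bibitem{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{Ke} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{KR} A. S. Kechris, C. Rosendal, \emph{Turbulence, amalgamation, and generic automorphisms of homogeneous structures}, Proc. Lond. Math. Soc. \textbf{94} (2007), 302--350.

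\bibitem{N70} S. Newhouse, \emph{Nondensity of axiom A(a) on $S^2$}, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970, 191--202.

\bibitem{N79} S. Newhouse, \emph{The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES \textbf{50} (1979), 101--151.

\bibitem{Pa} J. Palis, \emph{A differentiable invariant of topological conjugacies and moduli of stability}, Ast\'erisque \textbf{51} (1978), 335--346.

\bibitem{PT} J. Palis, F. Takens, \emph{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge University Press, 1993.

\bibitem{Pe} B. Peng, \emph{Anti-classification results for conjugacy of diffeomorphisms on manifolds}, arXiv:2505.09491.

\bibitem{Pl} R. V. Plykin, \emph{Sources and sinks of A-diffeomorphisms of surfaces}, Math. USSR Sb. \textbf{23} (1974), 233--253.

\bibitem{RW} R. C. Robinson, R. F. Williams, \emph{Finite stability is not generic}, Dynamical systems (Salvador, 1971), Academic Press, 1973, 451--462.

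\bibitem{Sh} M. Shub, \emph{Global stability of dynamical systems}, Springer, 1987.

\bibitem{Si} C. P. Simon, \emph{On a classification of a Baire set of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{77} (1971), 783--787.

\bibitem{S62} S. Smale, \emph{Dynamical systems and the topological conjugacy problem for diffeomorphisms}, Proc. Internat. Congr. Mathematicians (Stockholm, 1962), 490--496.

\bibitem{S66} S. Smale, \emph{Structurally stable systems are not dense}, Amer. J. Math. \textbf{88} (1966), 491--496.

\bibitem{S67} S. Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. \textbf{73} (1967), 747--817.

\bibitem{W} R. F. Williams, \emph{The ``DA'' maps of Smale and structural stability}, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970, 329--334.

\end{thebibliography}

\end{document}
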